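\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{CT*}{Compactness and cobordism theorem}
\newtheorem*{GL*}{Gluing theorem}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\symp}{\mathit{Symp}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\GW}{GW}

\begin{document}

\title{On common periodic points of commuting symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two commuting symplectomorphisms of a closed symplectic
manifold with non-zero Euler characteristic have a common periodic
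point, and a common fixed point if they are $C^1$-close to the
identity. The proof counts solutions of zero area of perturbed
Cauchy-Riemann equations on a torus. We also answer a question of
Mundet i Riera by showing that the symplectomorphism group of
$\T^4\times S^2$ is not Jordan.
\end{abstract}

\section{Statement and discussion of results}
\subsection{}
Let $M$ be a closed connected manifold; manifolds and maps are
$C^\infty$-smooth throughout. If $\chi(M)\ne0$, then every
diffeomorphism of $M$ has a periodic point by Fuller's
theorem~\cite{Fu}, and every diffeomorphism close to the identity has
a fixed point. Can such a point be found simultaneously for two
commuting diffeomorphisms? This problem goes back to the work of
Lima~\cite{Li} on commuting vector fields and of
Bonatti~\cite{Bo1,Bo2} on the stability of torus fibrations. Our main
result solves it for symplectomorphisms, in all dimensions.

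For a symplectic manifold $(M,\omega)$ of dimension $2n$ we write
$\symp(M)$ for the group of symplectomorphisms with the
$C^\infty$-topology, $\symp_0(M)$ for its identity component, and
$\widetilde\symp_0(M)$ for the universal cover of the latter.

\begin{theorem}\label{main}
Let $(M,\omega)$ be a closed symplectic manifold with $\chi(M)\ne0$,
and let $f$ and $g$ be commuting symplectomorphisms of $M$. Then:
\begin{itemize}
\item[(i)] $f$ and $g$ have a common periodic point, that is, the
  group they generate has a finite orbit;
\item[(ii)] if $f$ and $g$ have commuting lifts to
  $\widetilde\symp_0(M)$, in particular if they are sufficiently
  $C^1$-close to the identity, they have a common fixed point.
\end{itemize}
\end{theorem}

Part~(i) has no hypothesis on $\omega$, on the isotopy classes of the
maps, or on their fixed point sets. The last point is the essential
one. A finite fixed point set of $f$ is simply permuted by $g$, but
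one cannot reduce to this case, since a perturbation of $f$ destroys
the commutativity.

On surfaces the problem is understood without an invariant area form.
Bonatti~\cite{Bo1,Bo2} treated diffeomorphisms close to the identity;
the general case is due to Handel~\cite{Ha} and to Franks, Handel and
Parwani~\cite{FHP1,FHP2}. Their methods are two-dimensional. In higher
dimensions the results known to us concern vector fields: analytic
ones in dimension at most four~\cite{Bo3}, and smooth ones in
dimension three under additional hypotheses~\cite{BS,ABS}. To our
knowledge Theorem~\ref{main} is new in every dimension $2n\geqslant4$.
We make no claim about arbitrary diffeomorphisms, or about points
common to three or more maps.

The idea of the proof comes from Kokarev's paper~\cite{Ko}. There a
two-parameter family of symplectomorphisms is turned into a
perturbation of the Cauchy-Riemann equations. The energy identity
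shows that the only solutions in the relevant class are the orbits of
the family, and on a torus their algebraic number is $\pm\chi(M)$ by
the results of Kokarev and Kuksin~\cite{KK}. We twist the equations by
a pair of commuting symplectomorphisms instead. The solutions of zero
area are then the common fixed points, and their algebraic number is
an integer $N(f,g)$. In the situation of part~(ii) a two-parameter
family removes the twist. In general there is no such family, and the
new step is to show that the infinite matrix
$\bigl(N(f,g^{i+j})\bigr)_{i,j\in\Z}$ has finite rank.

\begin{example}
The condition $\chi(M)\ne0$ is needed even for Hamiltonian
diffeomorphisms close to the identity. On $\T^2=\R^2/\Z^2$ consider
$$
f(q,p)=(q+r\cos2\pi p,\,p),\qquad g(q,p)=(q+r\sin2\pi p,\,p).
$$
At a common periodic point both shifts are rational. Hence there is no
such point if $r^2$ is irrational.
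\end{example}

\begin{example}
The half-turns of $S^2$ about two perpendicular axes commute and have
no common fixed point. Thus part~(ii) fails for general commuting
pairs in $\symp_0(M)$.
\end{example}

\subsection{}
Each part of Theorem~\ref{main} follows from a more precise statement.
In the first one the Euler characteristic is replaced by the Lefschetz
number $L(f)$, and the map $g$ by a group, which need not be abelian.

\begin{theorem}\label{lef}
Let $f$ be a symplectomorphism of a closed symplectic manifold $M$
with $L(f)\ne0$. Let $G\subset\symp(M)$ be a finitely generated group
whose elements commute with $f$. Then $G$ has a normal subgroup $G_0$
of finite index such that every $g\in G_0$ has a common fixed point
with $f$.
\end{theorem}

The point depends on $g$ in general, as one sees by taking $f=\Id$ and
a dense subgroup $G$ of $SO(3)$. For cyclic groups we obtain a
restriction on centralisers.

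\begin{corollary}
If a symplectomorphism of a closed symplectic manifold has no periodic
points, then all symplectomorphisms commuting with it have zero
Lefschetz number.
\end{corollary}

The second statement involves the flux homomorphism
$\Flux:\widetilde\symp_0(M)\to H^1(M,\R)$, which sends an isotopy
generated by vector fields $X_s$ to $\int_0^1[\omega(X_s,\cdot)]\,ds$.

\begin{theorem}\label{flux}
Let $(M,\omega)$ be a closed symplectic manifold with $\chi(M)\ne0$,
and let $\tilde f,\tilde g\in\widetilde\symp_0(M)$ commute. Then the
underlying maps $f$ and $g$ have a common fixed point, and
$$
\int_M\Flux(\tilde f)\wedge\Flux(\tilde g)\wedge\omega^{n-1}=0.
$$
\end{theorem}

For surfaces of genus at least two the last identity is a theorem of
Kawasaki, Kimura, Matsushita and Mimura~\cite{KKMM}, who proved it by
means of quasimorphisms.

\subsection{}
The Euler characteristic plays a similar role for finite groups. A
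group is called {\it Jordan} if there is a constant $C$ such that each
of its finite subgroups has an abelian subgroup of index at most $C$.
The diffeomorphism group of $M$ is Jordan if
$\chi(M)\ne0$~\cite{Mu3}, whereas that of $\T^2\times S^2$ is not, as
Csik\'os, Pyber and Szab\'o discovered~\cite{CPS}. Mundet i Riera
proved that $\symp(\T^2\times S^2)$ is nevertheless Jordan for every
symplectic form~\cite{Mu1}. He also showed that the Hamiltonian group
of any closed symplectic manifold is Jordan, and that so is $\symp(M)$
if $b_1(M)=0$~\cite{Mu2}. He asked whether $\symp(M)$ is Jordan for
every closed $M$; see the survey~\cite{Mu4}. The change of variables
by a two-parameter family of symplectomorphisms, which underlies
Theorem~\ref{flux}, gives a short negative answer.

\begin{theorem}\label{jordan}
The symplectomorphism group of $\T^4\times S^2$, with the product of
the standard symplectic forms, is not Jordan.
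\end{theorem}

Products give examples in all even dimensions from six on. There are
none in lower dimensions; for dimension four this is a theorem of
Mundet i Riera and S\'aez-Calvo~\cite{MSC}.

\section{Preliminaries}
In this section we fix the notation and state the standard analytic
results in the form in which they are used.

\subsection{Perturbed Cauchy-Riemann equations}
For an $\omega$-compatible almost complex structure $J$ let
$S(J)\in(0,\infty]$ be the least area of a non-constant
$J$-holomorphic sphere. By Gromov compactness $S$ is lower
semicontinuous in the $C^\infty$-topology; see~\cite[Chapters~4
and~5]{MS}. In particular, it has a positive lower bound on any
compact family. It also satisfies
\begin{equation}\label{Sinv}
S(h_*J)=S(J)\qquad\text{for all }h\in\symp(M).
\end{equation}
The Hamiltonian vector field of a function $H$ is defined by
$\omega(\cdot,X_H)=dH$, and we set $h_*H=H\circ h^{-1}$.

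Fix $f\in\symp(M)$. By a {\it datum} $D$ we mean a smooth family
$D_{s,t}=(H_{s,t},J_{s,t})$ of functions and compatible almost complex
structures, parametrised by $\R^2$, such that $D_{s,t+1}=f_*D_{s,t}$.
We put $S(D)=\inf S(J_{s,t})$. A datum defines the equations
\begin{equation}\label{CR}
\partial_su+J_{s,t}(u)\bigl(\partial_tu-X_{H_{s,t}}(u)\bigr)=0,
\qquad u(s,t+1)=f(u(s,t))
\end{equation}
for maps $u:\R^2\to M$.

Let $g$ be a symplectomorphism commuting with $f$. A {\it toroidal
datum of type $g$} is a datum together with a length $\ell>0$ such
that $D_{s+\ell,t}=g_*D_{s,t}$. Its solutions are required to satisfy
in addition
$$
u(s+\ell,t)=g(u(s,t)).
$$
They are sections of the bundle $W=(\R^2\times M)/\Z^2$ over the torus
$\R^2/(\ell\Z\times\Z)$ with monodromies $g$ and $f$. The form
$\omega$ descends to a closed form $\Omega$ on $W$.

With $Q=[0,\ell]\times[0,1]$, define the {\it energy} and the {\it
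area} of a solution, and the {\it curvature} of the datum, by
\begin{gather*}
E(u)=\int_Q\omega(\partial_su,J_{s,t}\partial_su)\,ds\,dt,\qquad
\kappa(D)=\int_Q\max_M|\partial_sH_{s,t}|\,ds\,dt,\\
A(u)=\int_Q\Bigl(\omega(\partial_su,\partial_tu)
-\partial_s\bigl(H_{s,t}(u)\bigr)\Bigr)ds\,dt.
\end{gather*}
The second term in $A(u)$ matters only for the cylinders considered
below. On the torus it integrates to zero, so $A(u)$ is the value of
$[\Omega]$ on the section. By~\eqref{CR} the energy density equals
$\omega(\partial_su,\partial_tu)-dH_{s,t}(\partial_su)$. This gives
the energy identity
\begin{equation}\label{energy}
E(u)=A(u)+\int_Q(\partial_sH_{s,t})(u)\,ds\,dt
\leqslant A(u)+\kappa(D).
\end{equation}

The linearisation of~\eqref{CR} at $u$ is a real Cauchy-Riemann
operator. Its index is called the index of $u$, and $u$ is {\it
regular} if the operator is onto. On a closed surface the determinant
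line of such an operator is oriented by deforming the operator to a
complex linear one. Thus a regular solution of index zero has a sign.

We call a toroidal datum {\it admissible} if $\kappa(D)<S(D)$. This is
an open condition. For $a\leqslant0$ let $\mathfrak M_a(D)$ be the set
of solutions of index zero and area $a$. Both conditions depend only
on the homotopy class of the section.

\begin{CT*}
Let $D$ be an admissible toroidal datum and $a\leqslant0$. Then
$\mathfrak M_a(D)$ is compact, and after an arbitrarily small
perturbation of $H$ it consists of finitely many regular solutions. If
two data with this property are joined by a path of admissible data of
the same type, then the sums of the signs of these solutions agree.
\end{CT*}

Indeed, by~\eqref{energy} all solutions in question have energy at
most $\kappa(D)<S(D)$, so no sphere bubbles off. Since $H$ may depend
on $(s,t)$, its variations produce arbitrary vector fields along a
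solution. This gives transversality, for single data and for paths.
See~\cite[Chapters~4 and~8, Appendix~A]{MS}, and
compare~\cite[Section~2]{Ko}.

\subsection{Elements of Floer theory}
Let $D^0=(H^0_t,J^0_t)$ be a datum independent of $s$. Denote by
$\mathcal O$ the set of {\it orbits}, that is, of paths $x$ with
$\dot x=X_{H^0_t}(x)$ and $x(t+1)=f(x(t))$. They correspond to the
fixed points of $f^{-1}\circ\varphi$, where $\varphi$ is the time-one
map of $H^0$. If these fixed points are non-degenerate, we call $H^0$
non-degenerate; then $\mathcal O$ is finite. There are arbitrarily
small non-degenerate $H^0$. For such a function and a generic $J^0$,
all finite energy solutions of~\eqref{CR} are regular~\cite{FHS,DS}.
We then say that $D^0$ is regular.

A {\it cylindrical datum of type $g$} is a datum $D^g$ equal to $D^0$
for $s\leqslant0$ and to $g_*D^0$ for $s\geqslant1$. Energy, area and
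curvature are defined as above with $Q=\R\times[0,1]$,
and~\eqref{energy} remains valid. A solution of finite energy
converges to $x$ as $s\to-\infty$ and to $g\circ y$ as $s\to+\infty$,
for some $x,y\in\mathcal O$. After a small perturbation of $H$ in the
region $0<s<1$ all such solutions are regular, and we then say that
$D^g$ is regular.

Two cylindrical data $D^g$ and $D^h$ and a number $r>1$ define a
toroidal datum $D^g\#_rD^h$ of type $gh$ and length $2r$. It equals
$D^g_{s,t}$ for $0\leqslant s\leqslant r$ and $g_*D^h_{s-r,t}$ for
$r\leqslant s\leqslant2r$. Its curvature is
$\kappa(D^g)+\kappa(D^h)$.

\begin{GL*}
Let $D^0$ be regular and $\hbar>0$. Suppose that for every $g$ in a
group $G$ of symplectomorphisms commuting with $f$ we are given a
regular cylindrical datum $D^g$ with
\begin{equation}\label{small}
\kappa(D^g)<\hbar,\qquad S(D^g)>2\hbar.
\end{equation}
Let $\mathfrak M^g(x,y)$ be the set of its finite energy solutions
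from $x$ to $g\circ y$ of index zero and area at most $\hbar$. Then:
\begin{itemize}
\item[(i)] the sets $\mathfrak M^g(x,y)$ are finite;
\item[(ii)] given $g,h\in G$ and $a\leqslant0$, for all large $r$ the
  elements of $\mathfrak M_a(D^g\#_rD^h)$ are regular and correspond
  bijectively to the pairs
  $$
  (u,v)\in\bigcup_{x,y\in\mathcal O}
  \mathfrak M^g(x,y)\times\mathfrak M^h(y,x)
  \quad\text{with}\quad A(u)+A(v)=a;
  $$
\item[(iii)] there are signs $\sgn u$, attached to the elements of the
  sets $\mathfrak M^g(x,y)$, and signs $\varepsilon(x,y)$, depending
  only on $x$ and $y$, such that the solution corresponding to $(u,v)$
  has the sign $\varepsilon(x,y)\sgn u\,\sgn v$.
\end{itemize}
\end{GL*}

This is Floer's gluing theorem~\cite{Fl}; see~\cite[Lecture~3]{Sa} for
an exposition, \cite{DS} for the twisted periodicity condition,
and~\cite{Sch} for gluing along several ends. These sources exclude
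sphere bubbles by assumptions on $M$. Here, as in Chekanov's
work~\cite{Ch}, they are excluded by an energy bound. We explain how
the hypotheses enter.

By~\eqref{energy} and~\eqref{small}, every solution in~(i) or~(ii) has
energy less than $2\hbar$, so there is no bubbling. A sequence of
solutions in~(ii) with $r\to\infty$ therefore subconverges to a cyclic
chain, formed by a solution $u$ for $D^g$, a solution $v$ for $D^h$,
and possibly some non-stationary solutions for $D^0$. Indices and
areas add up. By regularity $u$ and $v$ have non-negative index and
the other pieces have positive index. Hence only $u$ and $v$ occur,
and both have index zero. Their areas exceed $-\hbar$
by~\eqref{energy} and have sum $a\leqslant0$, so both are less than
$\hbar$. Conversely, for large $r$ each such pair is close to exactly
one solution on the torus, which is regular. The same index count
excludes breaking in~(i).

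Part~(iii) expresses the existence of coherent
orientations~\cite{FH,BM}. Use $dg$ to identify the asymptotic
operator at $g\circ y$ with that at $y$. The index determines the
relative Chern class. Hence the linearised operators of the elements
of $\mathfrak M^g(x,y)$, for all $g$, lie in a single deformation
class of operators with fixed ends. Its determinant line is
orientable; we choose an orientation and define $\sgn u$ by comparing
it with the canonical orientation of an invertible operator. The sign
$\varepsilon(x,y)$ compares the result of gluing the orientations
chosen for $(x,y)$ and $(y,x)$ with the complex orientation on the
torus.

\subsection{Gromov-Witten invariants of genus one}\label{GWsect}
The following is needed only for Theorem~\ref{flux}. Let $W$ be a
closed symplectic manifold and $\sigma\in H_2(W,\Z)$ a class with
$c_1(\sigma)=0$. The genus one invariant without marked points is a
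rational number $\GW(\sigma)$ with three properties~\cite{FO,LT}; see
also~\cite{HS}.
\begin{itemize}
\item[(a)] It is constant along paths of symplectic forms.
\item[(b)] If it is non-zero, then for every compatible almost complex
  structure the class $\sigma$ contains a stable curve of genus one.
\item[(c)] If for some compatible almost complex structure all these
  stable curves are regular embedded tori, then $\GW(\sigma)$ is the
  sum of their signs.
\end{itemize}

\section{The proofs}
We keep $f\in\symp(M)$ fixed. The letters $g$ and $h$ stand for
symplectomorphisms commuting with $f$.

\begin{lemma}\label{count}
Let $a\leqslant0$, and let $D$ be an admissible toroidal datum of type
$g$ such that $\mathfrak M_a(D)$ consists of regular solutions. The
sum $N_a(f,g)$ of their signs does not depend on $D$, and it vanishes
for $a<0$. If $N_0(f,g)\ne0$, then $f$ and $g$ have a common fixed
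point.
\end{lemma}
\begin{proof}
Scaling $H$ down to zero preserves admissibility. All data with $H=0$
are admissible. Any two of them are joined by a path, since the length
can be varied and $J$ is a section of a bundle over $W$ with
contractible fibres. This proves the independence.

Now take $H=0$. By~\eqref{energy} we have $A(u)=E(u)$. Hence there are
no solutions of negative area, and a solution of zero area is
constant. The two periodicity conditions say that its value is fixed
by $f$ and by $g$. If there is no such point, then $\mathfrak M_0(D)$
is empty and $N_0(f,g)=0$.
\end{proof}

From now on we write $N(f,g)=N_0(f,g)$. The next computation is well
known; see~\cite{IP}, and~\cite{KK} for $f=\Id$.

\begin{lemma}\label{norm}
We have $N(f,\Id)=L(f)$.
\end{lemma}
\begin{proof}
Take a datum $D^0$ independent of $s$, with non-degenerate $H^0$, and
regard it as a toroidal datum of type $\Id$. Its curvature is zero, so
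it is admissible. By~\eqref{energy} the solutions of zero area are the
maps $u(s,t)=x(t)$ with $x\in\mathcal O$.

In a unitary trivialisation along $x$ the linearised operator is
$\partial_s+\mathcal A$, where $\mathcal A=i\partial_t+P(t)$ and
$P(t)$ is a loop of real symmetric matrices. Since $\mathcal A$ is
self-adjoint, the Fourier expansion in $s$ identifies both the kernel
and the cokernel of $\partial_s+\mathcal A$ with the kernel of
$\mathcal A$. The latter is trivial, so $u$ is regular of index zero.

Deform $P$ through symmetric loops to the scalar matrix $\pi$. The
final operator is complex linear and invertible, so the sign of $u$ is
given by the parity of the spectral flow of the operators
$\mathcal A$. This flow is a difference of Conley-Zehnder indices. The
parity of such an index is determined by the sign of $\det(1-\Psi)$,
where $\Psi$ is the linearised return map~\cite[Lecture~2]{Sa}. For
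$P=\pi$ we have $\Psi=-1$, and the determinant is positive. Thus the
sign of $u$ is the fixed point index of $f^{-1}\circ\varphi$ at
$x(0)$, and $N(f,\Id)=L(f^{-1})$. Finally, $L(f^{-1})=L(f)$, because
$\det(1-\Psi^{-1})=\det(1-\Psi)$ for symplectic matrices.
\end{proof}

The following lemma is the main step. It is suggested by the
field-theoretic picture~\cite{Sch,Se}, in which a count over a torus
is a trace on Floer homology. We do not need the homology itself.

\begin{lemma}\label{rank}
Let $G$ be a finitely generated group of symplectomorphisms commuting
with $f$. Then there is an integer $d$ such that all minors of order
$d+1$ of the matrix $\bigl(N(f,gh)\bigr)_{g,h\in G}$ vanish.
\end{lemma}
\begin{proof}
First we construct data satisfying~\eqref{small}, with the same
$\hbar$ for the whole group. Let $\Gamma$ be a finite symmetric
generating set containing the identity. Choose a family $J^0_t$ with
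$J^0_{t+1}=f_*J^0_t$. For $\gamma\in\Gamma$ the family $\gamma_*J^0$
has the same periodicity, because $\gamma$ commutes with $f$. Hence
there is a family $J^\gamma_{s,t}$ with this periodicity, equal to
$J^0$ for $s\leqslant0$ and to $\gamma_*J^0$ for $s\geqslant1$. By
compactness and~\eqref{Sinv} we can choose $\hbar>0$ with
$$
\inf\bigl\{S(J^\gamma_{s,t}):\gamma\in\Gamma,\ (s,t)\in\R^2\bigr\}
>2\hbar.
$$
Next choose a non-degenerate $H^0$ with $\max|H^0|<\hbar/2$. Perturb
$J^0$, and with it the families $J^\gamma$, so that $D^0=(H^0,J^0)$ is
regular. The displayed inequality persists by semicontinuity.

Write each $g\in G$ as a word $\gamma_1\cdots\gamma_k$ in $\Gamma$.
Concatenate in the variable $s$ the families
$$
J^{\gamma_1},\quad(\gamma_1)_*J^{\gamma_2},\quad\dots,\quad
(\gamma_1\cdots\gamma_{k-1})_*J^{\gamma_k},
$$
and reparametrise the result by $s\in[0,1]$. This gives a family $J^g$
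leading from $J^0$ to $g_*J^0$. By~\eqref{Sinv} the infimum of $S$ on
it exceeds $2\hbar$, however long the word is. Put
$$
H^g=(1-\rho(s))H^0+\rho(s)\,g_*H^0,
$$
where $\rho$ is a non-decreasing function equal to $0$ for
$s\leqslant0$ and to $1$ for $s\geqslant1$. The curvature of
$D^g=(H^g,J^g)$ is at most $2\max|H^0|<\hbar$. After a small
perturbation of $H^g$ the datum $D^g$ is regular and
satisfies~\eqref{small}.

Let $\Z[\R]$ be the ring of finite sums $\sum n_aT^a$ with $n_a\in\Z$
and $a\in\R$. In the notation of the gluing theorem, define its
elements
\begin{align*}
B_g(x,y)&=\sum_{u\in\mathfrak M^g(x,y)}\sgn u\cdot T^{A(u)},\\
Z(g,h)&=\sum_{x,y\in\mathcal O}\varepsilon(x,y)\,B_g(x,y)\,B_h(y,x).
\end{align*}
The second formula presents the matrix $\bigl(Z(g,h)\bigr)$ as the
product of a matrix with $d=|\mathcal O|^2$ columns and a matrix with
$d$ rows. Hence all its minors of order $d+1$ vanish.

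The data $D^g\#_rD^h$ are admissible by~\eqref{small}. By the gluing
theorem, for $a\leqslant0$ the coefficient of $T^a$ in $Z(g,h)$ is
$N_a(f,gh)$. By Lemma~\ref{count} it vanishes for $a<0$. Thus $Z(g,h)$
lies in the subring of sums with non-negative exponents, and its
constant term is $N(f,gh)$. On this subring taking the constant term
is a ring homomorphism. Applying it to the minors proves the lemma.
\end{proof}

\paragraph{Proof of Theorem~\ref{lef}.}
Choose a prime $p$ which does not divide $L(f)$. For $h\in G$ define a
function
$$
\nu_h:G\to\mathbb F_p,\qquad \nu_h(g)=N(f,gh)\bmod p.
$$
By Lemma~\ref{rank} these functions span a vector space $V$ of
dimension at most $d$. The right translation by $k\in G$ takes $\nu_h$
to $\nu_{kh}$, so $G$ acts linearly on $V$. As $V$ is a finite set,
the kernel $G_0$ of this action has finite index. For $g\in G_0$ we
have $\nu_g=\nu_{\Id}$. Evaluating at the identity and using
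Lemma~\ref{norm}, we get
$$
N(f,g)\equiv N(f,\Id)=L(f)\not\equiv0\pmod p.
$$
By Lemma~\ref{count} the maps $f$ and $g$ have a common fixed point.
\qed

\paragraph{Proof of Theorem~\ref{flux}.}
The elements $\tilde g$ and $\tilde f$ define a flat principal
$\widetilde\symp_0(M)$-bundle over $\T^2$. Its fibre is connected and
simply connected, so it has a section, which can be taken smooth. We
obtain a two-parameter family of symplectomorphisms with
$$
\phi_{s+1,t}=g\circ\phi_{s,t},\qquad\phi_{s,t+1}=f\circ\phi_{s,t},
$$
such that the paths $\phi_{s,0}\phi_{0,0}^{-1}$ and
$\phi_{0,t}\phi_{0,0}^{-1}$ represent $\tilde g$ and $\tilde f$. As
in~\cite{Ko}, we make the substitution
$$
(s,t,x)\longmapsto(s,t,\phi_{s,t}(x)).
$$
It identifies $\T^2\times M$ with the bundle $W$ of length $\ell=1$.
Let $\sigma$ be the class of $\T^2\times\{x\}$; clearly
$c_1(\sigma)=0$. Put $c=\langle[\Omega],\sigma\rangle$. By the
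definition of the flux,
$$
[\Omega]=[\omega]+ds\wedge\Flux(\tilde g)+dt\wedge\Flux(\tilde f)
+c\,ds\wedge dt.
$$
Locally $\Omega$ is pulled back from $M$, so $\Omega^{n+1}=0$.
Expanding this relation gives
\begin{equation}\label{c}
c\int_M\omega^n
=n\int_M\Flux(\tilde g)\wedge\Flux(\tilde f)\wedge\omega^{n-1}.
\end{equation}

We now compute $\GW(\sigma)$. A toroidal datum with $\partial_sH=0$
defines an almost complex structure on the total space of its bundle.
It equals $J_{s,t}$ on the fibres and takes $\partial_s$ to
$\partial_t+X_H$. It is compatible with the symplectic form
\begin{equation}\label{total}
\omega-dH\wedge dt+K\,ds\wedge dt,\qquad K>0,
\end{equation}
and the projection onto the torus is holomorphic. Consider a stable
curve of genus one whose projection has degree one. Exactly one of its
components is not contained in a fibre. This component projects
isomorphically, so it is the graph of a solution $u$ of~\eqref{CR}.
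The other components are then spheres in the fibres.
By~\eqref{energy}, the integral of $\omega-dH\wedge dt$ over the curve
equals
\begin{equation}\label{sum}
E(u)+\text{the total area of the spheres}.
\end{equation}

Apply this first to the untwisted bundle $\T^2\times M$ and an
$s$-independent datum with non-degenerate $H$. For a curve in the
class $\sigma$ the quantity~\eqref{sum} is zero. Hence there are no
spheres, and the curves are the graphs of the orbits. The normal
deformation operator of such a graph is the linearisation
of~\eqref{CR}. By the proof of Lemma~\ref{norm}, with $f=\Id$, the
graphs are regular and the sum of their signs is $\chi(M)$. By
property~(c) of Section~\ref{GWsect} we get $\GW(\sigma)=\chi(M)\ne0$.

Now apply it to $W$ and a datum with $H=0$, for which the
form~\eqref{total} is $\Omega+K\,ds\wedge dt$. Under our
identification this form and the one used in the previous paragraph
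both restrict to $\omega$ on the fibres. For large $K$ the segment
between them therefore consists of symplectic forms. By properties~(a)
and~(b) the class $\sigma$ contains a stable curve of genus one in
$W$. For it the quantity~\eqref{sum} equals $c$, and hence
$c\geqslant0$.

Replacing $\tilde g$ by $\tilde g^{-1}$ changes the sign of $c$,
by~\eqref{c}. Thus $c=0$, which is the identity for the fluxes.
Moreover, \eqref{sum} now gives $E(u)=0$. So $u$ is constant, and its
value is a common fixed point of $f$ and $g$. \qed

\paragraph{Proof of Theorem~\ref{main}.}
For part~(i) we first recall Fuller's argument. The map $f$ acts
invertibly on $H_*(M,\mathbb Q)$. By the Cayley-Hamilton theorem the
identity is a linear combination of positive powers of this action.
Hence $\chi(M)=L(\Id)$ is a linear combination of the numbers $L(f^j)$
with $j\geqslant1$, and one of them is non-zero. Theorem~\ref{lef},
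applied to this $f^j$ and the group generated by $g$, gives a point
fixed by $f^j$ and by $g^k$ for some $k\geqslant1$.

For commuting lifts part~(ii) is contained in Theorem~\ref{flux}.
Weinstein's chart identifies a $C^1$-neighbourhood $U$ of the identity
in $\symp(M)$ with a convex set of closed
$1$-forms~\cite[Chapter~10]{MS0}. If $f$ and $g$ are sufficiently
$C^1$-close to the identity, the straight paths $f_t$ and $g_t$ to
them in this chart are so small that the loop
$f_tg_tf_t^{-1}g_t^{-1}$ stays in $U$. This loop is then contractible,
so the two paths define commuting lifts. \qed

\paragraph{Proof of Theorem~\ref{jordan}.}
Let $S^2\subset\R^3$ be the unit sphere, with the area form
$\omega_S(v,v')=\langle w,v\times v'\rangle$ at the point $w$. On
$\T^4\times S^2$ we use the coordinates $(q,p,w)$, where
$q,p\in\R^2/\Z^2$, and the form $\sum dp_i\wedge dq_i+\omega_S$.
Denote by $\mathcal G$ the group of diffeomorphisms of
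$\T^2\times S^2$ of the form
$$
(q,w)\longmapsto(q+\tau,\phi(q)w),\qquad
\tau\in\T^2,\quad\phi:\T^2\to SO(3).
$$
We show that $\mathcal G$ embeds into $\symp(\T^4\times S^2)$ and is
not Jordan.

The embedding is an instance of minimal coupling~\cite{St}: the
variables $p$ absorb the perturbation produced by the family $\phi$.
Define $\xi_i(q)\in\R^3$ by
$\phi^{-1}(\partial\phi/\partial q_i)\,w=\xi_i\times w$, and put
$$
\theta^\phi_i(q,w)=\langle\xi_i(q),w\rangle,\qquad
\theta^\phi=\theta^\phi_1dq_1+\theta^\phi_2dq_2.
$$
We have $\omega_S(\xi\times w,v)=\langle\xi,v\rangle$ for $v$ tangent
to the sphere. The Maurer-Cartan equation reads
$\partial_1\xi_2-\partial_2\xi_1+\xi_1\times\xi_2=0$. Hence the
pull-back of $\omega_S$ under $(q,w)\mapsto\phi(q)w$ is
$$
\omega_S+\sum_idq_i\wedge\langle\xi_i,dw\rangle
+\langle\xi_1\times\xi_2,w\rangle\,dq_1\wedge dq_2
=\omega_S-d\theta^\phi.
$$
The shift $p_i\mapsto p_i+\theta^\phi_i$ adds $d\theta^\phi$ to
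$\sum dp_i\wedge dq_i$. Therefore
$$
(q,p,w)\longmapsto\bigl(q+\tau,\;p+\theta^\phi(q,w),\;\phi(q)w\bigr)
$$
is a symplectomorphism. The composition of $(\tau,\phi)$ and
$(\tau',\phi')$ in $\mathcal G$ is $(\tau+\tau',\phi'')$ with
$\phi''(q)=\phi(q+\tau')\phi'(q)$, and the Leibniz rule gives
$$
\theta^{\phi''}(q,w)=\theta^\phi(q+\tau',\phi'(q)w)
+\theta^{\phi'}(q,w).
$$
So we have defined a homomorphism, which is clearly injective.

It remains to find the finite Heisenberg groups of~\cite{CPS} inside
$\mathcal G$. Let $R_\alpha$ be the rotation by $2\pi\alpha$ about a
fixed axis, and let $k$ be a positive even integer. Consider the
following transformations of $\R^2\times S^2$:
\begin{gather*}
h_1(q,w)=(q+e_1/k,\,R_{-q_2}w),\qquad h_2(q,w)=(q+e_2/k,\,w),\\
h_3(q,w)=(q,\,R_{1/k}w).
\end{gather*}
The map $h_3$ has order $k$ and commutes with $h_1$ and $h_2$, and
$h_2h_1=h_3h_1h_2$. Hence $h_1^k$ and $h_2^k$ commute with all three
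maps. Since $k$ is even, the loop $q_2\mapsto R_{kq_2}$ is
contractible in $SO(3)$. So there is a smooth map
$\psi:\R^2\to SO(3)$ with
$$
\psi(q+e_1)=\psi(q)R_{kq_2},\qquad\psi(q+e_2)=\psi(q).
$$
The substitution $(q,w)\mapsto(q,\psi(q)w)$ conjugates $h_1^k$ and
$h_2^k$ to the translations by $e_1$ and $e_2$. The conjugates of
$h_1$, $h_2$, $h_3$ therefore descend to elements of $\mathcal G$.
They generate a group of order $k^3$, formed by the distinct elements
$h_1^ih_2^jh_3^l$ with $0\leqslant i,j,l<k$.

Two such elements commute if and only if $ij'-i'j\equiv0\pmod k$. The
image of an abelian subgroup in $(\Z/k)^2$ is thus isotropic for a
perfect pairing, and has at most $k$ elements. Consequently every
abelian subgroup has index at least $k$. As $k$ is arbitrarily large,
$\mathcal G$ is not Jordan. \qed

\end{document}
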